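\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,hyperref,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\dG}{d\Gamma}
\newcommand{\tb}{\tilde\beta}
\newcommand{\tk}{\tilde\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title[A uniform charge gap for the Laughlin phase]{A uniform charge gap for the Laughlin phase\\ at every odd denominator}
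\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every fermionic Laughlin state has a charge gap. For each odd $\ell$, Haldane's pseudo-potential Hamiltonian on the sphere is bounded below by a positive constant, independent of the size of the system, as soon as the flux is smaller than that of the Laughlin state at filling $1/\ell$. This was known for $\ell=3$ only, as a consequence of the recently established spectral gap. Our proof uses neither a neutral gap nor decay of correlations in the associated Coulomb plasma, both of which are expected to fail for large $\ell$. It is based on Read's order parameter. In an over-compressed state this is a section of a negative line bundle, and we bound its failure to be holomorphic by the interaction energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

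Laughlin's theory of the fractional quantum Hall effect~\cite{Laughlin} asserts that two-dimensional electrons in a strong magnetic field form an incompressible liquid at filling factor $1/\ell$, with $\ell$ odd. The standard setting in which to test this assertion, free of boundary effects, is Haldane's~\cite{Haldane}. The electrons move on a sphere $\Sp$ of area $\pi Q$ threaded by $Q$ flux quanta. In spinor coordinates $(u,v)$, $|u|^2+|v|^2=1$, the lowest Landau level (LLL) is the space $\fh_Q$ of homogeneous polynomials of degree $Q$, a representation of $SU(2)$ of spin $Q/2$. The Laughlin state
\begin{equation}\label{eq:Lau}
\Psi_{\rm Lau}=\prod_{1\le i<j\le N}(u_iv_j-u_jv_i)^\ell
\end{equation}
belongs to $\bigwedge^N\fh_Q$ for $Q=\ell(N-1)$. It is annihilated by the pseudo-potential Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_{1\le i<j\le N}\ \sum_{r<\ell,\ r\ \rm odd}P^{(r)}_{ij},
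\end{equation}
where $P^{(r)}$ projects a pair onto relative angular momentum $r$, i.e.\ onto spin $Q-r$. Such operators describe the short-range limit of repulsive interactions~\cite{TK,SY}.

The kernel of $H$ in $\bigwedge^N\fh_Q$ consists of the multiples of~\eqref{eq:Lau}. It is thus non-trivial if and only if $Q\ge\ell(N-1)$. Calling the liquid incompressible amounts to two claims about the threshold density $1/(\pi\ell)$:

\smallskip
\noindent\textbf{A.} States of zero energy do not exceed it, even locally.

\smallskip
\noindent\textbf{B.} To exceed it, if only by one elementary charge, costs an energy that does not tend to zero in the thermodynamic limit.
\smallskip

Claim \textbf{A} is the subject of the work of Lieb, Rougerie and Yngvason~\cite{LRY}, which is our starting point. They proved it, in the plane, for averages on length scales $\gg N^{1/4}$, and Thoma~\cite{Thoma1} reached large microscopic scales. These results hold for all $\ell$. They rest on the plasma analogy, hence on the exact presence of the factor~\eqref{eq:Lau}, and a gap has to be postulated to justify restricting attention to the kernel of $H$.

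Claim \textbf{B} is the existence of a \emph{charge gap}, the quantity responsible for thermally activated transport. It has been studied numerically since~\cite{HR}, and it would follow from a uniform spectral gap above the kernel of $H$, see~\cite{Rougerie,LNWY}. For $\ell=3$ such a spectral gap has recently been proved~\cite{OpenAI,SK}, by explicit sum-of-squares certificates for an inequality $H^2\ge cH$. This route cannot be expected to settle the question for all $\ell$. Simulations indicate that the plasma $|\Psi_{\rm Lau}|^2$ freezes near $\ell=70$~\cite{CLWH}, and the gap to \emph{neutral} excitations is conjectured to close for large $\ell$, cf.~\cite{LNWY}. To our knowledge \textbf{B} has remained open for every $\ell\ge5$, including the experimentally observed filling $1/5$.

In this paper we prove \textbf{B} for all odd $\ell$:
\begin{equation*}
\boxed{H\ge c_\ell>0\ \mbox{ whenever } Q<\ell(N-1).}
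\end{equation*}
No information on the phase of the plasma is needed, and no numerical computation. Section~\ref{sec:main} contains the statements and a description of the method. The proofs occupy Sections~\ref{sec:calc} to~\ref{sec:proof}.

\section{Main results}\label{sec:main}

\subsection{The charge gap}

Throughout, $\ell\ge3$ is odd. For $N\le Q+1$ we denote by $E(N,Q)$ the lowest eigenvalue of~\eqref{eq:H} on $\bigwedge^N\fh_Q$.

\begin{theorem}[\textbf{Uniform charge gap}]\label{thm:main}\mbox{}\\
For every odd $\ell\ge3$ there is a constant $c_\ell>0$ such that
\begin{equation}
E(N,Q)\ge c_\ell\qquad\mbox{for all $N$, $Q$ with } Q<\ell(N-1).
\end{equation}
\end{theorem}

Since $E(N,Q)=0$ in all other cases, the two customary definitions of the charge gap are covered.

\begin{corollary}[\textbf{Quasi-particle and electron addition energies}]\mbox{}\\
For $N\ge2$ and $Q=\ell(N-1)$,
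\begin{align*}
E(N,Q-1)+E(N,Q+1)-2E(N,Q)&\ge c_\ell,\\
E(N+1,Q)+E(N-1,Q)-2E(N,Q)&\ge c_\ell.
\end{align*}
\end{corollary}

\begin{remark}[Scope]\label{rem:scope}\mbox{}\\
The constant $c_\ell$ is not explicit. We make no claim about neutral excitations. Nor do we prove that $E(N,Q)$ grows linearly with $\ell(N-1)-Q$, which would give a kink in the thermodynamic energy density. The Pauli principle is used throughout, so bosons are not covered.\hfill$\diamond$
\end{remark}

\subsection{A density bound for arbitrary states}

One step of the proof extends Claim \textbf{A} beyond the kernel of $H$. We identify $z\in\Sp$ with the point of $\R^2$ that has the same azimuth and whose modulus is the chordal distance from $z$ to the north pole. This preserves areas.

\begin{proposition}[\textbf{Local incompressibility at positive energy}]\label{pro:dens}\mbox{}\\
Let $0\le F\in C_c^\infty(\R^2)$ and $\eps>0$, and put $f=F(\cdot/\rho)$. There is a constant $C$ such that, for large $\rho$, $Q\ge Q_0(\rho)$, all $N$ and all normalized $\Psi\in\bigwedge^N\fh_Q$,
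\begin{equation}\label{eq:dens}
\Big\la\Psi,\sum_{j=1}^Nf(z_j)\Psi\Big\ra\le\frac1{\pi\ell}\int f+\eps\rho^2+C\la\Psi,H\Psi\ra .
\end{equation}
\end{proposition}

Only the energy near the support of $f$ is actually needed, see~\eqref{eq:densloc}.

\subsection{Proof outline: Read's order parameter}\label{sec:outline}

Read's operator~\cite{Read} (see also~\cite{GM}, and~\cite{CS} for a second-quantized treatment) removes an electron at a point $x$ together with the $\ell$ flux quanta attached to it. In planar notation,
\[
(R_x\Psi)(z_2,\dots,z_N)=\Psi(x,z_2,\dots,z_N)\prod_{j\ge2}(z_j-x)^{-\ell},
\]
with polar parts discarded. If $H\Psi=0$ there are no poles and $x\mapsto R_x\Psi$ is holomorphic. It is however a section of a line bundle of degree $Q-\ell(N-1)$. When this is negative, $R_x\Psi$ can be recovered from its $\bar\partial$-derivative by Cauchy's formula, and this derivative contains one of the pair annihilators that make up $H$.

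The theorem would follow at once if $R_x$ were a partial isometry. It is not: the division weights the state by the exponential of the Coulomb potential that the other electrons generate at $x$. Rare accumulations of charge are thereby amplified by powers of $N$. We split the potential at a large but fixed length $\rho$ into a short-range and a long-range part, and proceed as follows.

\begin{enumerate}
\item A Bochner-type identity bounds the short-range weight in terms of a weighted interaction energy (Section~\ref{sec:short}).
\item We build this weighted energy into an auxiliary Hamiltonian $\bH\le C(\rho)H$. We arrange that a ground state of $\bH$, when multiplied by the long-range weight, acquires an energy of order $\rho^{-2}\log^2\rho$ only (Section~\ref{sec:aux}).
\item In the square of Cauchy's formula the long-range weights can be moved from one point to another. The resulting inequality contains only the \emph{total} energy of the weighted state, with a constant independent of $Q$ (Section~\ref{sec:cauchy}).
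\item The other side of that inequality is shown to be at least of order $\rho^{-1}$ (Section~\ref{sec:proof}). For large $\rho$ the ground state energy of $\bH$ is then at least of this order too.
\end{enumerate}

Step (2) is essential. With $H$ in place of $\bH$, the error $\rho^{-2}\log^2\rho$ would be multiplied by the norm of the short-range weight, which is exponentially large in $\rho^2$.

\begin{remark}[Related results]\mbox{}\\
For $\ell=3$, Theorem~\ref{thm:main} is contained in~\cite{OpenAI,SK}, with explicit constants that were improved in~\cite{Gao}. Seidel and Tang~\cite{ST} prove a gap for the bosonic Moore--Read Hamiltonian and report further proofs for the Laughlin states at $1/2$ and $1/3$. In quasi-one-dimensional geometries, gaps were obtained in~\cite{NWY,LNSWY}. Liang and Yao~\cite{LY} prove that the energy density is positive at any fixed excess filling, for a class of Hamiltonians that includes $\ell=3$. Proposition~\ref{pro:dens} is a statement of the same kind.

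As for the method, weighted $\bar\partial$-identities were used by Berndtsson and Ortega-Cerd\`a~\cite{BOC} to prove sampling inequalities for holomorphic functions of one variable. Step (1) is also a quantum relative of Thoma's maximum principle for the Coulomb gas~\cite{Thoma2}. Conjugating an eigenvalue equation by an exponential weight is the classical device of~\cite{CT,Agmon}.\hfill$\diamond$
\end{remark}

\section{Exponentials of Toeplitz operators}\label{sec:calc}

Potentials projected to the LLL do not commute. We show here that the exponentials we need can nevertheless be reordered at a bounded cost.

\subsection{Notation}

The north pole is $0$, $|x-y|$ is the chordal distance, $\la z\ra=1+|z|$ and $t=|z|^2=Q|u|^2$. Radial functions are written as functions of $t\in[0,Q]$, so that $dz=\pi\,dt$, and a prime on them is a $t$-derivative. We let $\Delta$ be one quarter of the Laplace--Beltrami operator. Thus $\Delta f=(t(1-t/Q)f')'$ for radial $f$.

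Let $\fh=\fh_Q$, with orthonormal basis $\varphi_m\propto u^mv^{Q-m}$ and projector $P$, whose kernel obeys $|P(z,z')|\lesssim e^{-|z-z'|^2/2}$. On the fermionic Fock space, $c_m$ annihilates $\varphi_m$ and $n_m=c_m^*c_m$. A subscript $x$ on a radial function or on an operator indicates that it has been rotated from $0$ to $x$. This is unambiguous up to a phase that will not matter. We write $\Gamma(a)=\bigoplus_n a^{\otimes n}$ and $\dG(a)=\sum_ja_j$. By the Pauli principle,
\begin{equation}\label{eq:pauli}
\|\dG(a)\|\le\|a\|_1,\qquad\|\Gamma(1+a)\|\le e^{\|a\|_1},
\end{equation}
where $\|a\|_1$ is the trace norm. For a real function $f$ we put
\[
T_f=PfP,\qquad \sN(f)=\dG(T_f),\qquad A(f)=\sN(f)-\frac1{\pi\ell}\int f .
\]
In particular $\|\sN(f)\|\lesssim\|f\|_{L^1}$. The same objects for $\fh'=\fh_{Q-\ell}$, on the same sphere, are $P'$, $T_f'$, $\sN'(f)$, and Subsection~\ref{sec:reorder} applies to them as well.

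The length $\rho$ is always large, $S=\rho^2$, and $Q\ge Q_0(\rho)$. Constants do not depend on $\rho$, $Q$, $N$ or on positions unless indicated, and $o(1)$ refers to the limit $Q\to\infty$ followed by $\rho\to\infty$.

\subsection{Reordering}\label{sec:reorder}

Call $w\ge0$ \emph{tame} if $w(z)\le Ce^{C|z-z'|}w(z')$. For such $w$, we write $a=\cO(w)$ if the integral kernel of $a$ satisfies
\[
|a(z,z')|\le C_n\,w(z)\,e^{-n|z-z'|}\quad\mbox{for every }n .
\]
Then $\cO(w)\cO(w')=\cO(ww')$. An operator on $\fh$ that is $\cO(w)$ has trace norm $\lesssim\int w$, as one sees by expanding it in coherent states. We call it \emph{negligible} if $\int w\lesssim1$. We use the tame majorants
\[
d_1f(z)=\sup_y|\nabla f(y)|e^{-|y-z|},\qquad d_2f(z)=\sup_y\big(|\nabla^2f(y)|+Q^{-1/2}|\nabla f(y)|\big)e^{-|y-z|}.
\]
In this section all symbols are real, with Lipschitz constant $\lesssim1$.

\begin{lemma}[\textbf{Kernel estimates}]\label{lem:kernel}\mbox{}\\
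With a suitably normalized Poisson bracket,
\begin{align}
&T_f-fP=\cO(d_1f),\qquad e^{-f}e^{T_f}P-P=\cO(d_1f),\label{eq:k1}\\
&[T_f,T_g]=\cO(d_1f\,d_1g),\qquad i[T_f,T_g]-T_{\{f,g\}}=\cO(d_1f\,d_2g+d_2f\,d_1g).\label{eq:k2}
\end{align}
If $a=\cO(w)$ acts on $\fh$, then $[T_f,a]$ and $e^{T_f}ae^{-T_f}-a$ are $\cO(w\,d_1f)$.
\end{lemma}

\begin{proof}
The kernel of $o=T_f-fP$ is $\int P(z,y)(f(y)-f(z))P(y,z')dy$. The operator $G(s)=e^{-sf}e^{sT_f}P$ solves $\dot G=e^{-sf}oe^{sf}G$, with a generator that is again $\cO(d_1f)$. The Dyson series, summed in Schur norms with weight $e^{n|z-z'|}$, gives~\eqref{eq:k1}. The last assertion follows from it.

To evaluate the kernel of $[T_f,T_g]$ at $(z,z')$, subtract $f(z)$ and $g(z)$ from the symbols. This gives the first part of~\eqref{eq:k2}. For the second, replace the symbols by the spherical harmonics of degree one that vanish at $z$ and have the same gradients there. Their Toeplitz operators are generators of rotations, for which the formula is exact up to a factor $1+O(1/Q)$.
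\end{proof}

\begin{lemma}[\textbf{Reordering exponentials}]\label{lem:reorder}\mbox{}\\
Let $a,b$ be operators on $\fh$ of the form $T_f+\cO(1)$. If $[a,b]$ and $c$ are negligible, then $e^{a+c}e^{-a}$, $e^ae^be^{-a-b}$ and their inverses differ from $1$ by negligible operators. Conjugation by $e^a$ preserves negligibility.
\end{lemma}

\begin{proof}
The same Dyson series shows that $e^{-f}e^aP=\cO(1)$, which gives the last claim. The two products are time-ordered exponentials of $e^{sa}ce^{-sa}$ and of $e^{sa}(a-e^{sb}ae^{-sb})e^{-sa}$ respectively, and these generators are negligible.
\end{proof}

In view of~\eqref{eq:pauli}, in a norm $\|\Gamma(e^{a_1})\cdots\Gamma(e^{a_n})\Psi\|$ we may therefore permute and merge factors whose exponents have negligible commutators, and drop negligible terms from the exponents. The norm changes by a bounded factor. We refer to this as \emph{reordering}. Call $f$ and $g$ \emph{compatible} if $[T_f,T_g]$ is negligible. In that case
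\begin{align}
\|e^{\sN(f+g)/2}\Psi\|^2&\lesssim\|e^{\sN(f)}\Psi\|\,\|e^{\sN(g)}\Psi\|,\label{eq:holder}\\
e^{\sN(f+g)}&\asymp e^{\sN(f)/2}e^{\sN(g)}e^{\sN(f)/2}.\label{eq:sandwich}
\end{align}
Applying~\eqref{eq:pauli} to the generators in the last proof, we see that~\eqref{eq:sandwich} holds for any $f,g$ with the constant $\exp(C\int d_1f\,d_1g)$. In the same way,
\begin{equation}\label{eq:L1}
e^{A(f)}\le\exp\big(C_0\|f-g\|_{L^1}\big)\,e^{A(g)},
\end{equation}
where $C_0$ depends only on a bound for the Lipschitz constant of $g$.

A radial symbol will be called \emph{logarithmic} if $|f^{(n)}(t)|\lesssim(1+t)^{-n}$ for $n=1,2,3$. Then $|\nabla^nf|\lesssim\la z\ra^{-n}$.

\begin{lemma}[\textbf{Logarithmic symbols}]\label{lem:log}\mbox{}\\
If $f,g$ are logarithmic, then $f_x$ and $g_y$ are compatible, uniformly in $x,y$. If moreover $\|\Delta f\|_{L^1}\lesssim1$, then $G=e^{\sN(f)}$ satisfies, for $0<\eps<1$,
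\begin{equation}\label{eq:presence}
G\lesssim\int_{|x|\le1}G_x\,dx,\qquad n_mG\le C_m\int_{|x|\le1}\big(\eps^{-3}n_{0,x}+\eps\big)G_x\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Let $d=2+|x-y|$. By cutting off $f'$, write $f=f^<+f^>$ with logarithmic terms that are constant for $|z|\ge d$ and for $|z|\le d/2$ respectively. Do the same for $g$. The commutators involving $f^<$ or $g^<$ are negligible by~\eqref{eq:k2}, because $\la z-x\ra^{-1}\la z-y\ra^{-1}$ has a bounded integral over $|z-x|\lesssim d$. Next, $T_{f_x^>}$ commutes with $T_{g_x^>}$, so $g^>_y$ can be replaced by $g_y^>-g_x^>$. The remaining commutator is then $\cO(d(d+|z-x|)^{-3})$, which is negligible.

For $|x|\le1$, let $x_1=x,x_2,x_3,x_4$ be its images under quarter turns about $0$. By Taylor's formula,
\[
\Big\|f-\frac14\sum_if_{x_i}\Big\|_{L^1}\lesssim\|\Delta f\|_{L^1}+\int\la z\ra^{-3}dz\lesssim1 .
\]
Hence~\eqref{eq:L1} and~\eqref{eq:holder} give $\|G^{1/2}\Psi\|\lesssim\prod_i\|G_{x_i}^{1/2}\Psi\|^{1/4}$, and so
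\[
G\lesssim\eps^{-3}G_x+\eps\,(G_{x_2}+G_{x_3}+G_{x_4}).
\]
Integration over $x$ yields the first bound in~\eqref{eq:presence}. For the second, we put the inequality between $c_{0,x}^*$ and $c_{0,x}$, multiply by $e^{f(0)}$ and then integrate. On the left the angular integration leaves a positive combination of the $n_mG$. On the right we use $e^{f(0)}c_{0,x}^*G_xc_{0,x}\asymp n_{0,x}G_x$ and $e^{f(0)}c_{0,x}^*G_{x_i}c_{0,x}\lesssim G_{x_i}$. The latter is a case of~\eqref{eq:pull} below.
\end{proof}

\subsection{Pair annihilators}

A one- or two-particle vector $\phi$ is \emph{localized at $x$} if it is bounded by $C_n\prod_je^{-n|z_j-x|}$ for every $n$. Its annihilator $c(\phi)$ then has bounded norm. Since $e^{\sN(g)}c(\phi)e^{-\sN(g)}=c(\Gamma(e^{-T_g})\phi)$, Equation~\eqref{eq:k1} gives, for a $j$-particle vector,
\begin{equation}\label{eq:pull}
\|e^{\sN(g)}c(\phi)\Psi\|\lesssim e^{-jg(x)}\|e^{\sN(g)}\Psi\|,\qquad
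\|e^{\sN(g)}c(\phi)^*\Psi\|\lesssim e^{jg(x)}\|e^{\sN(g)}\Psi\| .
\end{equation}
Let $\phi_{r,x}$ be the coherent vector at $x$ in the range of $P^{(r)}$, normalized by $P^{(r)}=\int|\phi_{r,x}\ra\la\phi_{r,x}|dx$. It is localized at $x$. With the column of operators $B_x=(c(\phi_{r,x}))_{r<\ell}$ we have $H=\int B_x^*B_x\,dx$. For tame $\chi$ we define the weighted energies
\begin{equation}\label{eq:weighted}
\cH(g,\chi)=\int\chi(x)\,e^{2g(x)}\,B_x^*\,e^{A(g)}B_x\,dx .
\end{equation}

\begin{lemma}[\textbf{Conjugation by a smooth weight}]\label{lem:pair}\mbox{}\\
Let $|\nabla\xi|\lesssim1/\rho$ and $B_x^\xi=e^{2\xi(x)}e^{\sN(\xi)}B_xe^{-\sN(\xi)}$. Then
\begin{multline}\label{eq:pair}
\int\chi e^{2g}\,(B_x^\xi-B_x)^*e^{A(g)}(B^\xi_x-B_x)\,dx\\
\lesssim\rho^{-2}\,\cH(g,\chi)+e^{A(g)}\int\chi\,\big(d_2\xi+(d_1\xi)^2\big)^2 .
\end{multline}
\end{lemma}

\begin{proof}
The components of $B_x^\xi$ annihilate the vectors $\Gamma(e^{\xi(x)-T_\xi})\phi_{r,x}$. Let $\lambda$ be the spherical harmonic of degree one with $\lambda(x)=0$ and $\nabla\lambda(x)=\nabla\xi(x)$. By Taylor's formula and~\eqref{eq:k1}, this vector equals $\phi_{r,x}-\sN(\lambda)\phi_{r,x}$, plus $(d_2\xi+(d_1\xi)^2)(x)$ times a localized vector. By~\eqref{eq:pull} the last piece gives the second term in~\eqref{eq:pair}. Since $\sN(\lambda)$ generates rotations, $\sN(\lambda)\phi_{r,x}$ lies in the range of $P^{(r)}$. It is thus a superposition of the $\phi_{r,x'}$ with coefficients bounded by $C_n\rho^{-1}e^{-n|x-x'|}$. Schur's test with the tame weight $\chi e^{2g}$ gives the first term.
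\end{proof}

\section{The short-range part of Read's operator}\label{sec:short}

\subsection{Splitting the Coulomb potential}

Let $M:\fh'\to\fh$ be multiplication by $u^\ell$ and $\Pi$ the projector on its range, which is spanned by the $\varphi_m$ with $m\ge\ell$. Division by $u^\ell$ is the left inverse $M^{-1}=(M^*M)^{-1}M^*$. Read's operator at the pole is
\begin{equation}\label{eq:Read}
R=\Gamma(M^{-1})\,c_0 .
\end{equation}
The potential that goes with it is $U=-\ell\log((t+\ell/2)/Q)$. One computes $-\Delta U=\nu-\ell/Q$, where $\nu$ is the multiple of $(t+\ell/2)^{-2}$ with $\int_0^Q\nu\,dt=\ell$. Using the averaging operator $J_S=(1-S\Delta)^{-1}$, we split $U=\beta+\kappa$ with $\beta=SJ_S\nu$. Then
\begin{equation}\label{eq:split}
\Delta\beta=\frac\beta S-\nu,\qquad\Delta\kappa=\frac\ell Q-\frac\beta S,\qquad\int_0^Q\beta\,dt=\ell S .
\end{equation}
These symbols will act on $\fh'$. Their counterparts on $\fh$ are
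\begin{equation}\label{eq:tilde}
\tb=\beta+v_1-v_S,\qquad\tk=\kappa+v_S,\qquad\mbox{where }v_s=\frac{\ell^2}{s+t}.
\end{equation}

\begin{lemma}[\textbf{The two potentials}]\label{lem:pot}\mbox{}\\
All these symbols are logarithmic, with Laplacians bounded in $L^1$. Moreover, with $l(t)=\log(2+S/(1+t))$,
\begin{gather}
|\kappa^{(n)}|\lesssim\frac{l(t)}{(S+t)(1+t)^{n-1}}\quad(n=1,2,3),\qquad\kappa'=-\frac\ell t+O\Big(\frac S{t^2}\Big)\quad(t\ge S),\label{eq:pot1}\\
\kappa=\ell\log\frac Q{S+t}+O(1),\qquad\beta(0)=\ell\log S+O(1),\label{eq:pot2}\\
d_1\tk\lesssim\frac1{\rho+|z|},\qquad d_2\tk\lesssim\frac{\log\rho}{S+t},\qquad d_n\tb\lesssim\frac S{\la z\ra^n(S+t)}\quad(n=1,2).\label{eq:pot3}
\end{gather}
In the limit, $\tb(\rho\,\cdot)\to F_0$ in $W^{1,1}$ and $\nabla[\tk(\rho\,\cdot)]\to\nabla\kappa_\infty$ locally uniformly. Here $F_0(z)=2\ell\,\mathrm K_0(2|z|)>0$, with $\mathrm K_0$ the modified Bessel function, and $\kappa_\infty=-\ell\log|z|^2-F_0$.
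\end{lemma}

\begin{proof}
The kernel of $J_S$ is the Yukawa potential of the sphere. It is positive, has mass one, and equals $(\pi S)^{-1}(\log(S/|x-y|^2)+O(1))$ for $|x-y|\le\rho$. It decays exponentially on the scale $\rho$ with all its derivatives, and tends to $2(\pi S)^{-1}\mathrm K_0(2|x-y|/\rho)$ as $Q\to\infty$. Convolving with $\nu$ gives the value of $\beta(0)$, the bound $0\le\beta\lesssim l(t)$ for $t\le S$, the bounds $|\nabla^n\beta|\le C_nS^2|z|^{-4-n}$ for $t\ge S$, and the limit of $\beta$. The other statements follow from $\beta+\kappa=U$ and the integrated form of~\eqref{eq:split},
\[
t\Big(1-\frac tQ\Big)\kappa'(t)=\frac{\ell t}Q-\frac1S\int_0^t\beta=-\ell\Big(1-\frac tQ\Big)+\frac1S\int_t^Q\beta .\qedhere
\]
\end{proof}

The short-range weight and the corresponding local energy are
\begin{equation}\label{eq:Wh}
W=e^{A(\tb)},\qquad h=\cH(\tb,e^{-|\,\cdot\,|}).
\end{equation}
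Note that $e^{\sN(\tb)}\asymp\Lambda W$ with $\Lambda=e^SS^\ell$. For $0<m<\ell$ the vector $\varphi_m\wedge\varphi_0$ has relative angular momentum less than $\ell$. It is therefore a rapidly decaying superposition of the $\phi_{r,x}$, and
\begin{equation}\label{eq:pairh}
n_0n_mW\asymp S^{2\ell}(c_mc_0)^*W(c_mc_0)\lesssim h\qquad(0<m<\ell).
\end{equation}

\begin{lemma}[\textbf{The norm of the division}]\label{lem:div}\mbox{}\\
We have $\|\log M^*M+T'_U\|_1\lesssim1$. Moreover, for $0\le p\le2$,
\begin{equation}\label{eq:div}
\big\|e^{(p-1)\sN'(\kappa)/2}\,\Gamma(M^{-1})\Psi\big\|^2\asymp\Lambda\,\big\|W^{1/2}e^{p\sN(\tk)/2}\,\Gamma(\Pi)\Psi\big\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
All the operators are diagonal. Let $\mathsf E_{a,b}$ denote the expectation when $t/Q$ has the Beta distribution with parameters $a,b$. For radial $f$ the eigenvalues are $(T_f)_m=\mathsf E_{m+1,Q-m+1}f$ and $(T'_f)_{m-\ell}=\mathsf E_{m+1-\ell,Q-m+1}f$. We have $(M^*M)_j=\prod_{i=1}^\ell(j+i)/(Q-\ell+1+i)$, and $\mathsf E_{a,b}\log(t/Q)=\psi(a)-\psi(a+b)$ with $\psi$ the digamma function. Hence $\log(M^*M)_j$ and $-(T'_U)_j$ both equal
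\[
\ell\log\frac{j+1}Q+\frac{\ell(\ell-1)}{2(j+1)}+O\big((j+1)^{-2}+Q^{-1}\big),
\]
which is the first claim. Integration by parts gives
\begin{equation}\label{eq:beta}
\begin{split}
\mathsf E_{a+1,b}f-\mathsf E_{a,b}f&=\frac{Qb}{(a+b)(a+b+1)}\,\mathsf E_{a+1,b+1}f',\\
\mathsf E_{a+1,b-1}f-\mathsf E_{a,b}f&=\frac Q{a+b}\,\mathsf E_{a+1,b}f' .
\end{split}
\end{equation}
Using the first identity $\ell$ times we obtain, for logarithmic $f$,
\begin{equation}\label{eq:shift}
(T'_f)_{m-\ell}=(T_{f-\ell f'})_m+O\big((m+1)^{-3/2}+Q^{-1}\big).
\end{equation}
By~\eqref{eq:pot1}, $\beta-\ell\beta'-\tb$ and $\kappa-\ell\kappa'-\tk$ are bounded in $L^1$. So the logarithms of the one-body weights on the two sides of~\eqref{eq:div} agree on $\Pi\fh$ up to a bounded trace norm.
\end{proof}

\subsection{A Bochner identity}

The raising operator $\dG(u\partial_v)/\sqrt Q$ is
\[
L^*=\sum_m\sqrt{\alpha_m}\,c^*_{m+1}c_m,\qquad\alpha_m=(m+1)(1-m/Q).
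\]
It commutes with $c_0$. Let $\tau$ be a diagonal operator with $\tau_m>0$ for $m\ge m_0$ and $\tau_m=0$ for $m<m_0$. For $m\ge m_0$ put
\begin{equation}\label{eq:q}
q_m=\alpha_m\Big(\frac{\tau_{m+1}}{\tau_m}-1\Big)-\alpha_{m-1}\Big(\frac{\tau_m}{\tau_{m-1}}-1\Big),\qquad\frac{\tau_{m_0}}{\tau_{m_0-1}}:=0 .
\end{equation}
With $\fd=\sqrt{\alpha_{\ell-1}}\,c_\ell^*c_{\ell-1}c_0$, we consider two cases:
\begin{align*}
\mbox{(I)}&\quad m_0=0,&\Phi&=\Gamma(\tau^{1/2}),&D&=0,&\mathsf q&=\dG(q);\\
\mbox{(II)}&\quad m_0=\ell,&\Phi&=\Gamma(\tau^{1/2})c_0,&D&=\Gamma(\tau^{1/2})\fd,&\mathsf q&=\dG(q)-1 .
\end{align*}

\begin{lemma}[\textbf{Bochner inequality}]\label{lem:bochner}\mbox{}\\
In both cases, for every smooth $\omega>0$ and every $\Psi$,
\begin{multline}\label{eq:bochner}
\int\omega\,\la\Phi_x\Psi,\mathsf q_x\Phi_x\Psi\ra\,dx\\
\le\int\Big(\Delta\omega\,\|\Phi_x\Psi\|^2+\omega\|D_x\Psi\|^2+C|\nabla\omega|\,\|\Phi_x\Psi\|\,\|D_x\Psi\|\Big)dx .
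\end{multline}
In case {\rm(I)}, if $\tau=e^{T_f}$ with $f$ logarithmic, then $q_m=(T_{\Delta f})_m+O((m+1)^{-2})$.
\end{lemma}

\begin{proof}
Let $\tilde L^*=\sum_{m\ge m_0}(\alpha_m\tau_{m+1}/\tau_m)^{1/2}c_{m+1}^*c_m$. By construction,
\[
\Phi L^*=\tilde L^*\Phi+D,\qquad[\tilde L,\tilde L^*]\Phi-\Phi[L,L^*]=\mathsf q\,\Phi .
\]
Put $\Xi=\tilde L\Phi-\Phi L$. These relations give $\Xi L^*-\tilde L^*\Xi=\mathsf q\Phi+\tilde LD-DL$. In terms of the derivations $\partial=[L,\cdot\,]$ and $\bar\partial=[\,\cdot,L^*]$ we find $\partial(\Phi^*\Phi)=\Phi^*\Xi+D^*\Phi$, and then
\[
\bar\partial\partial(\Phi^*\Phi)=\Xi^*\Xi-D^*D+\Phi^*\mathsf q\Phi+\partial(\Phi^*D)+\bar\partial(D^*\Phi).
\]
After conjugation by a rotation, $\partial$ and $\bar\partial$ are invariant vector fields on $SU(2)$ and the left side is $\Delta_x(\Phi_x^*\Phi_x)$. Dropping $\Xi^*\Xi$ and integrating by parts against $\omega$ gives~\eqref{eq:bochner}.

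For a diagonal one-body operator $a$, put $\delta_m=a_{m+1}-a_m$. The Laplacian $\bar\partial\partial a$ has the entries $\alpha_m\delta_m-\alpha_{m-1}\delta_{m-1}$, and it equals $T_{\Delta f}$ if $a=T_f$. So $q_m-(T_{\Delta f})_m$ is the first difference of $\alpha_m(e^{\delta_m}-1-\delta_m)$. By~\eqref{eq:beta}, $\delta_m=O((m+1)^{-1})$ and $\delta_m-\delta_{m-1}=O((m+1)^{-2})$, whence the last claim.
\end{proof}

\subsection{Bound on the short-range weight}

We say that $\omega>0$ is \emph{slowly varying} if $|\nabla\omega|^2/\omega+|\Delta\omega|\lesssim\omega/S$.

\begin{proposition}[\textbf{The local energy controls the short-range weight}]\label{pro:W}\mbox{}\\
For slowly varying $\omega$ we have, on the whole Fock space,
\begin{equation}\label{eq:W}
\int\omega(x)W_x\,dx\lesssim\int\omega+S\int\omega(x)\,h_x\,dx .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first bound $n_0W$. Use case (II) with $\tau=(M^{-1})^*e^{-T'_\kappa}M^{-1}$. Let $j=m-\ell$, $\delta_j=(T'_\kappa)_{j+1}-(T'_\kappa)_j$ and $\alpha'_j=(j+1)(Q-\ell-j)/Q$. Then $\alpha_m\tau_{m+1}/\tau_m=\alpha_j'e^{-\delta_j}$, so that
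\[
q_m=\alpha'_j(e^{-\delta_j}-1)-\alpha'_{j-1}(e^{-\delta_{j-1}}-1)+\frac\ell Q .
\]
Linearizing in $\delta$ gives $(T'_{-\Delta\kappa+\ell/Q})_j=(T'_\beta)_j/S$. By~\eqref{eq:pot1} and~\eqref{eq:beta} the remainder is $O(l(j)^2(S+j)^{-2})$, whose sum is $O(1/S)$. On the other hand $\log\tau_m=(T'_\beta)_j$ up to a summable error, by Lemma~\ref{lem:div}. Consequently
\[
S\mathsf q=X+O(1),\qquad X:=\sum_{m\ge\ell}n_m\log\tau_m-S .
\]
Now $e^{-S}\Phi^*\Phi=O:=c_0^*\Gamma(\Pi)e^Xc_0$, and $e^{-S}D^*D\lesssim h$ by~\eqref{eq:div} with $p=0$ and~\eqref{eq:pairh}. Thus~\eqref{eq:bochner} gives
\[
\int\omega\,\big(c_0^*\Gamma(\Pi)(X-C)e^Xc_0\big)_x\,dx\lesssim S\int\omega\,h_x\,dx .
\]
Since $e^X\le(X-C)e^X+e^{C}$, we conclude that $\int\omega\,O_x\lesssim\int\omega+S\int\omega\,h_x$. The same bound holds for $n_0W$. Indeed, $O\asymp S^\ell c_0^*\Gamma(\Pi)Wc_0$, so $n_0W\lesssim O+\sum_{0<m<\ell}n_0n_mW\lesssim O+h$.

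\medskip
\noindent\textbf{Step 2.} To remove the factor $n_0$, use case (I) with $f=\tb$. By~\eqref{eq:split} and~\eqref{eq:pauli},
\[
\mathsf q\ge\frac{\sN(\beta)}S-C\sum_m\frac{n_m}{(m+1)^2}\ge1-o(1)+\frac{\log W}S-C\sum_m\frac{n_m}{(m+1)^2}.
\]
We have $W\log W\ge-1$, and the terms with $m>m_1$ contribute at most $1/2$ if $m_1$ is a large constant. Hence
\[
\int\omega\,W_x\lesssim\int\omega+\sum_{m\le m_1}\int\omega\,(n_mW)_x .
\]
Insert~\eqref{eq:presence}, with $\eps$ so small that the term proportional to $\eps$ is absorbed by the left side. Step 1 then gives~\eqref{eq:W}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:dens}]
With $\chi=(1+t/S)^{-2}\le1$ we prove the stronger inequality
\begin{equation}\label{eq:densloc}
A(f)\le\eps\rho^2+C\,\cH(0,\chi).
\end{equation}
Apply Proposition~\ref{pro:W} with a fixed length $\rho_1$ in place of $\rho$, and call the corresponding symbol $\tb_1$. The function $\omega=f+\eps\chi$ is slowly varying on the scale $\rho_1$ when $\rho$ is large. Using $A\le e^A$ on the left of~\eqref{eq:W} and~\eqref{eq:pauli} on the right,
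\[
A(\omega*\tb_1)\le C\rho^2+C(\rho_1)\,\cH(0,\chi).
\]
Here $\|\omega*\tb_1-\omega\int\tb_1\|_{L^1}\le C(\rho_1)\rho$ and $\int\tb_1\ge\pi\ell\rho_1^2$. Also $A(f)\le A(\omega)+C\eps\rho^2$. Choosing $\rho_1$ large gives~\eqref{eq:densloc}, with $C\eps$ in place of $\eps$.
\end{proof}

\section{An auxiliary Hamiltonian}\label{sec:aux}

Fix an exponent $1<p\le1+1/(4\ell)$ whose conjugate $p'=p/(p-1)$ is a power of $2$. It will be chosen in Section~\ref{sec:proof}, and constants may depend on it. For radial $f$, let $f^{(s)}$ be the average of $f_x$ over the circle $|x|^2=s$. For $S\le s\le Q/2$ we define
\begin{equation}\label{eq:tilts}
y_s=\tk-\tk^{(s)},\qquad\theta_s=\frac{4\ell}{\sqrt{Ss}},\qquad\kappa_s=\tk-\theta_sy_s,\qquad K_s=\frac p2\,\sN(\kappa_s).
\end{equation}
We also allow $s=0$, with $\theta_0=0$ and $\kappa_0=\tk$. The operator $e^{K_0}$ is the long-range weight. The other $e^{K_s}$ are small modifications of it, needed in Lemma~\ref{lem:major}. We put
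\[
\eta=\rho^{-2}\log^2\rho .
\]

\begin{proposition}[\textbf{A Hamiltonian that tolerates the long-range weight}]\label{pro:aux}\mbox{}\\
There is a rotation-invariant operator $\bH$, conserving the particle number, with
\begin{equation}\label{eq:aux1}
\int h_x\,dx\le\bH\le C(\rho)H
\end{equation}
and such that, for all $s$,
\begin{equation}\label{eq:aux2}
\re\big(e^{K_s}\,\bH\,e^{-K_s}\big)\ge\frac14\,\bH-C\eta .
\end{equation}
\end{proposition}

The obvious candidate $\int h_x\,dx$ will not do. Conjugation multiplies $W_x$ by a phase, which is of order one if the density is non-uniform on the scale $\rho$. But this phase is the derivative of $A(\tb_x)$ along an area-preserving flow. Where it is not small, a deformed weight is exponentially larger than $W_x$. We therefore add finitely many deformed weights to the Hamiltonian, with exponentially small coefficients.

\subsection{A family of deformed weights}

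For $a\in\R^2$ let $\xi_a=\frac p2\kappa_\infty(\cdot-a)$. The constant $C_0$ is that of~\eqref{eq:L1} for Lipschitz constant $1$, and $F_0$ is as in Lemma~\ref{lem:pot}.

\begin{lemma}[\textbf{A finite family closed under deformations}]\label{lem:family}\mbox{}\\
Let $\hat F_0\in C_c^\infty(\R^2)$ be given. There is a finite family $\fF$ of non-negative functions in $C_c^\infty(\R^2)$, with costs $c_F>0$, that has the following property. Put $\hat F=F$ for $F\in\fF$, and assign the cost zero to $F_0$ and to the function $0$. For each $F\in\fF\cup\{F_0\}$ there is $\sigma>0$ such that, for every $a$ and either sign, some $F'\in\fF\cup\{0\}$ satisfies
\begin{equation}\label{eq:family}
C_0\big\|F\pm\sigma\{\hat F,\xi_a\}-F'\big\|_{L^1}+c_{F'}\le c_F+\frac{3\sigma}8 .
\end{equation}
\end{lemma}

\begin{proof}
The field $\nabla\kappa_\infty$ is continuous and vanishes at infinity, and $F_0>0$. For small $\sigma_0$ the functions $F_0\pm\sigma_0\{\hat F_0,\xi_a\}$ are thus non-negative, and they form a precompact subset of $L^1$. Approximate them within $\sigma_0/(8C_0)$ by finitely many non-negative functions in $C_c^\infty$. We call these the seeds and give them the cost $\sigma_0/4$. This settles the case $F=F_0$. Let $\Theta=4C_0(1+\max\|F\|_{L^1})$, the maximum being over the seeds.

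The Hamiltonian flow of $\xi_a$ rotates the circle of radius $r$ about $a$ with an angular velocity $\Omega(r)$ proportional to $r^{-1}\partial_r\kappa_\infty$. This behaves like $\log r$ at $0$ and like $r^{-2}$ at infinity, and $r|\Omega|+r|\partial_r\Omega|$ is bounded. Replacing $\Omega(r)$ by $\Omega(\sqrt{r^2+\delta^2})$ gives smooth vector fields that obey the same bound and converge uniformly as $\delta\to0$. Compositions of such flows, run forwards or backwards for a total time at most $\Theta+1$, preserve areas. Their Lipschitz constants and displacements are bounded \emph{independently of $\delta$}. So the functions $F$ obtained by transporting a seed in this way have supports in a fixed disk, and $\|\nabla F\|_{L^1}\le C$.

We can therefore fix $\delta$ and a finite set of centers such that, for all these $F$ and all $a$, the bracket $\{F,\xi_a\}$ is within $1/(16C_0)$ in $L^1$ of the derivative of $F$ along one of the finitely many smooth fields. With these fields fixed, the $F$ are bounded in $C^2$. For a sufficiently small $\sigma\le1$, the function $F\pm\sigma\{F,\xi_a\}$ is then within $\sigma/(8C_0)$ of the function $F'$ obtained by transporting $F$ for the time $\pm\sigma$. We may also assume $\sigma\|\{F,\xi_a\}\|_{L^1}\le1$.

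Let $\fF$ consist of the results, listed with repetitions, of $n\le\lceil\Theta/\sigma\rceil$ such steps applied to a seed. Give them the cost $(\sigma_0+n\sigma)/4$. Then~\eqref{eq:family} holds if $n$ is not maximal. If $n$ is maximal, then $c_F\ge\Theta/4$ and~\eqref{eq:family} holds with $F'=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:aux}}

We take $\hat F_0$ close to $F_0$ in $W^{1,1}$, to be specified in Step 2. For $F\in\fF$ and $g\in SU(2)$, let $f_g$ and $\chi_g$ be the rotations by $g$ of $F(\cdot/\rho)$ and of $(1+t/S)^{-2}$. With Haar measure of total mass $\pi Q$, define
\begin{equation}\label{eq:bH}
\bH=H+\int h_x\,dx+\sum_{F\in\fF}e^{-c_FS}\int\cH(f_g,\chi_g)\,dg .
\end{equation}
Then~\eqref{eq:aux1} follows from~\eqref{eq:pauli}. Write $\xi=p\kappa_s/2$ and $K=K_s$. By~\eqref{eq:pot3},
\begin{equation}\label{eq:omega}
\big(d_2\xi+(d_1\xi)^2\big)^2\lesssim\omega:=(\omega_0+\omega_0^{(s)})\log^2\rho,\qquad\omega_0=(S+t)^{-2}.
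\end{equation}
The function $\omega$ is slowly varying, and $\int\omega+S\sup\omega\lesssim\eta$.

\medskip
\noindent\textbf{Step 1: the phase.} Consider one of the terms $\cH(f,\chi)$ in~\eqref{eq:bH}, with $f=0$, $f=\tb_x$ or $f=f_g$. By Lemma~\ref{lem:kernel},
\[
e^{T_\xi}T_fe^{-T_\xi}=T_f+[T_\xi,T_f]+\cO\big(d_1f\,(d_1\xi)^2\big).
\]
Hence $e^{-T_f/2}e^{T_\xi}e^{T_f}e^{-T_\xi}e^{-T_f/2}$ is a time-ordered exponential. Its generator differs from $iT_{\{f,\xi\}}$ by an operator of trace norm
\[
\lesssim\int\Big(d_1f\,d_1\xi\,(d_1f+d_1\xi)+d_1f\,d_2\xi+d_2f\,d_1\xi\Big)\lesssim\frac{\log\rho}\rho .
\]
With $Y=\sN(\{f,\xi\})=A(\{f,\xi\})$ we thus have, in operator norm,
\[
e^Ke^{A(f)}e^{-K}=e^{A(f)/2}\big(e^{iY}+o(1)\big)e^{A(f)/2}.
\]
In $e^K\cH(f,\chi)e^{-K}$ this operator stands between $(B_x^{-\xi})^*$ and $B_x^\xi$. Lemma~\ref{lem:pair} and the Cauchy--Schwarz inequality give
\begin{multline}\label{eq:step1}
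\re\big(e^K\cH(f,\chi)e^{-K}\big)\\
\ge\int\chi e^{2f}B_x^*\,e^{A(f)/2}\Big(\cos Y-\frac14\Big)e^{A(f)/2}B_x\,dx-Ce^{A(f)}\int\chi\omega .
\end{multline}

\noindent\textbf{Step 2: where the phase is large.} For $f=0$ we have $Y=0$. Otherwise let $F\in\fF\cup\{F_0\}$ be the profile of $f$. Let $\hat f$ be the correspondingly rotated $\hat F(\cdot/\rho)$, and $\hat Y=A(\{\hat f,\xi\})$. By~\eqref{eq:pauli} and Lemma~\ref{lem:pot}, we can choose $\hat F_0$ once and for all so that $\|Y-\hat Y\|\le1/8$. Since $\cos\frac12>\frac78$,
\[
\cos Y-\frac14\ge\cos\hat Y-\frac38\ge\frac12-2e^{-\sigma S/2}\sum_\pm e^{\pm\sigma S\hat Y},
\]
with $\sigma$ as in Lemma~\ref{lem:family}. We have $\int d_1f\,d_1(S\{\hat f,\xi\})\lesssim\log\rho$. The general form of~\eqref{eq:sandwich} therefore gives
\[
e^{A(f)/2}e^{\pm\sigma S\hat Y}e^{A(f)/2}\le\rho^C\exp A\big(f\pm\sigma S\{\hat f,\xi\}\big).
\]
After rescaling by $\rho$ about the center of $f$, the last symbol equals $F\pm\sigma\{\hat F,\xi_a\}+o(1)$ in $L^1$, for a suitable $a$. This follows from Lemma~\ref{lem:pot} and $\theta_s\lesssim1/S$. It is uniform in the position of the center, because $\rho\nabla\xi$ is small at distances $\gg\rho$ from the pole. Let $f'$ be the symbol that corresponds to $F'$ in~\eqref{eq:family}. By~\eqref{eq:L1},
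\[
e^{-c_FS-\sigma S/2}\,e^{A(f)/2}e^{\pm\sigma S\hat Y}e^{A(f)/2}\le e^{-\sigma S/16}\,e^{-c_{F'}S}\,e^{A(f')} .
\]
The factor $e^{-\sigma S/16}$ absorbs the powers of $\rho$ that arise from $\chi e^{2f}$ and, if $F'=0$, from the integration over $g$. As $\fF$ is finite, the first terms on the right of~\eqref{eq:step1} add up to at least $(\frac12-o(1))\bH$.

\medskip
\noindent\textbf{Step 3: the remaining errors.} For $H$, the last term in~\eqref{eq:step1} is $O(\eta)$. For $\int h_x\,dx$, Proposition~\ref{pro:W} bounds it by a multiple of
\begin{equation}\label{eq:vac}
\int\omega(x)W_x\,dx\lesssim\eta\,(1+\bH).
\end{equation}
For $f=f_g$ we claim that
\begin{equation}\label{eq:vac2}
e^{A(f)}\le e^{c_FS/2}+C\,\cH(f,\chi_g).
\end{equation}
Let $\|\Psi\|=1$ and $\Psi'=e^{A(f)/2}\Psi$. We may assume $\|\Psi'\|^2\ge e^{c_FS/2}$. Since $\la\Psi',e^{-A(f)}\Psi'\ra=1$, Jensen's inequality shows that the expectation of $A(f)$ in the normalized state $\Psi'$ is at least $c_FS/2$. By~\eqref{eq:densloc} with $\eps=c_F/4$, that of $\cH(0,\chi_g)$ is then $\gtrsim S$. Lemma~\ref{lem:pair} now gives
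\[
\la\Psi,\cH(f,\chi_g)\Psi\ra=\int\chi_g\|B_x^{f/2}\Psi'\|^2dx\ge\frac13\la\Psi',\cH(0,\chi_g)\Psi'\ra-\frac CS\|\Psi'\|^2\gtrsim\|\Psi'\|^2,
\]
which proves~\eqref{eq:vac2}. Multiply~\eqref{eq:vac2} by $e^{-c_FS}\int\chi_g\omega$ and integrate over $g$. The result is again $\lesssim\eta(1+\bH)$. Together with Step 2 this proves~\eqref{eq:aux2}.\qed

\section{Cauchy's formula with long-range weights}\label{sec:cauchy}

From now on the particle number satisfies
\begin{equation}\label{eq:k}
1\le k:=\ell(N-1)-Q\le\ell .
\end{equation}
We regard~\eqref{eq:Read} as a map from $\bigwedge^N\fh$ to $\bigwedge^{N-1}\fh'$, and put $D=\Gamma(M^{-1})\fd$. The next lemma is the only place where the sign of $k$ matters.

\begin{lemma}[\textbf{Cauchy's formula for Read's operator}]\label{lem:cauchy}\mbox{}\\
We have $R=\int G(x)D_x\,dx$, with a scalar kernel obeying $|G(x)|\le1/(\pi|x|)$.
\end{lemma}

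\begin{proof}
The group $SU(2)$ acts on such maps by conjugation. Let $\mathcal L_3$ and $\mathcal L_+$ be its generators. The orbital $\varphi_m$ has weight $m-Q/2$, so $R$ has weight $Q/2-\ell(N-1)/2=-k/2$. Since $u\partial_v$ commutes with multiplication by $u$, we have $\mathcal L_+R=-\sqrt Q\,D$. For $\zeta\in\mathbb C$ the matrix
\[
g_\zeta=\frac1{\sqrt{1+|\zeta|^2}}\begin{pmatrix}1&-\bar\zeta\\ \zeta&1\end{pmatrix}\qquad\mbox{satisfies}\qquad g_\zeta^{-1}\partial_{\bar\zeta}\,g_\zeta=-\frac{\mathcal L_++\zeta\mathcal L_3}{1+|\zeta|^2}.
\]
Hence $\mathcal R(\zeta)=(1+|\zeta|^2)^{-k/2}g_\zeta R$ obeys $\partial_{\bar\zeta}\mathcal R=\sqrt Q\,(1+|\zeta|^2)^{-1-k/2}g_\zeta D$. It vanishes at infinity because $k>0$. So $R=\mathcal R(0)=-\pi^{-1}\int\zeta^{-1}\partial_{\bar\zeta}\mathcal R\,d^2\zeta$. The rotation $g_\zeta$ takes the pole to a point $x$ with $|x|^2=Q|\zeta|^2/(1+|\zeta|^2)$, and $dx=Q(1+|\zeta|^2)^{-2}d^2\zeta$. The bound on $G$ follows from $k\ge1$.
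\end{proof}

\subsection{Moving the weights}

Let $\gamma$ be a rotation-invariant density matrix on $\bigwedge^N\fh$. With $\|\cdot\|_2$ the Hilbert--Schmidt norm, put
\begin{equation}\label{eq:I}
\tilde D_x=e^{-\sN'(\kappa_x)/2}D_x\gamma^{1/2},\qquad I(|x-y|)=\big\|e^{p\sN'(\kappa_y)/2}\tilde D_x\big\|_2^2 .
\end{equation}
By invariance, the last norm indeed depends only on the distance.

\begin{proposition}[\textbf{A scale-invariant estimate}]\label{pro:HLS}\mbox{}\\
We have
\begin{equation}\label{eq:HLS}
\big\|e^{(p-1)\sN'(\kappa)/2}R\,\gamma^{1/2}\big\|_2^2\lesssim\int I(|x|)\,dx .
\end{equation}
\end{proposition}

\begin{proof}
Write $V_x=\sN'(\kappa_x)$. By Lemma~\ref{lem:cauchy}, the left side is at most
\[
\iint\big|\big\la\tilde D_y,\,e^{V_y/2}e^{(p-1)V_0}e^{V_x/2}\tilde D_x\big\ra\big|\,\frac{dx\,dy}{|x||y|}.
\]
By Lemmas~\ref{lem:reorder} and~\ref{lem:log}, the product of the three exponentials equals
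\[
e^{(V_x+(p-1)V_0)/2}\;\Gamma(1+c)\;e^{(V_y+(p-1)V_0)/2}
\]
with $c$ negligible. Note that the weights at $x$ and $y$ have changed sides. Now
\[
\frac{V_y+(p-1)V_0}2=\frac1p\cdot\frac{pV_y}2+\frac1{p'}\cdot\frac{pV_0}2 .
\]
As $p'$ is a power of $2$, we can interpolate by iterating~\eqref{eq:holder}. In terms of the sides $r_0=|x-y|$, $r_1=|x|$, $r_2=|y|$ of the triangle $0,x,y$, the scalar product is thus
\[
\lesssim I(r_0)^{1/p}\big(I(r_1)I(r_2)\big)^{1/(2p')} .
\]
Next, $1/(r_1r_2)=w_0^{1/p}(w_1w_2)^{1/(2p')}$ with
\[
w_0=\frac{r_0^{p-1}}{(r_1r_2)^{(p+1)/2}},\qquad w_1=\frac{r_1^{1/2}}{r_2^{3/2}r_0},\qquad w_2=\frac{r_2^{1/2}}{r_1^{3/2}r_0}.
\]
So the integrand is $\lesssim\sum_iw_iI(r_i)$. Since $1<p<3$, the integral of $w_i$ over the vertex opposite to the side $r_i$ is bounded uniformly. By rotation invariance any one of the three vertices can be held fixed, and~\eqref{eq:HLS} follows.
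\end{proof}

For $p=1$ the integral of $w_0$ would diverge logarithmically with $Q$. This is the reason for taking $p>1$.

\subsection{Pulling the weights back}

The weights in~\eqref{eq:I} act after the division by $u_x^\ell$. To compare $I$ with an energy, we must make them act before it. Given $x$, choose $r$ with
\[
r^2\in\{2^jS:j\ge0\},\qquad r^2\le Q/2,\qquad r^2\asymp S+|x|^2 .
\]

\begin{lemma}[\textbf{Commutation with the division}]\label{lem:pullback}\mbox{}\\
For every $\Psi$,
\[
\big\|e^{p\sN'(\kappa)/2}e^{-\sN'(\kappa_x)/2}\,\Gamma(M_x^{-1})\Psi\big\|^2\lesssim\Lambda\,\big\|e^{-p\sN(v_S-v_{r^2})/2}\,W_x^{1/2}e^{K_0}\Psi\big\|^2 .
\]
\end{lemma}

\begin{proof}
For a Lipschitz function $f$ let
\[
b_x(f)=M_xT'_fM_x^{-1}+f(x)(1-\Pi_x)-T_f,
\]
so that $T_f'M_x^{-1}=M_x^{-1}(T_f+b_x(f))$. We claim that
\begin{equation}\label{eq:b}
b_x(f)=\cO\Big(\frac{d_1f}{\la z-x\ra}\Big),\qquad b_x(f)-b_0(f)=\cO\Big(\frac{\la x\ra\,d_1f}{\la z\ra\la z-x\ra}\Big).
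\end{equation}
Since $b_x(1)=0$, the kernel of $b_x(f)$ at $(z,z')$ is $(f(x)-f(z))(P-\Pi_x)(z,z')$ plus
\[
\int(f(y)-f(z))\Big[\frac{u_x(z)^\ell}{u_x(y)^\ell}P'(z,y)\,\Pi_x(y,z')-P(z,y)P(y,z')\Big]dy .
\]
The kernel of $P-\Pi_x$ has Gaussian decay away from $x$. Also $\Pi_x(y,z')$ is holomorphic in $y$ with a zero of order $\ell$ at $x$, so the integrand is not singular. Let $(z,y)$ denote the Hermitian product of unit spinors and $y^\perp$ the antipode of $y$. Up to factors $\pi^{-1}(1+O(1/Q))$, the kernels $P$ and $P'$ are $(z,y)^Q$ and $(z,y)^{Q-\ell}$. Since $u_x$ is linear in the spinor,
\[
\frac{u_x(z)}{u_x(y)}=(z,y)+(z,y^\perp)\,e_x(y),\qquad e_x(y)=\frac{u_x(y^\perp)}{u_x(y)},
\]
where
\[
|(z,y^\perp)|=\frac{|z-y|}{\sqrt Q},\qquad|e_x(y)|\le\frac{\sqrt Q}{|y-x|},\qquad|e_x(y)-e_0(y)|=\frac{\sqrt Q\,|x|}{|y|\,|y-x|}.
\]
Expanding the $\ell$-th power proves the first part of~\eqref{eq:b}, and the second for $|z|\ge4\la x\ra$. For the other $z$, the second part follows from the first.

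Now let $\kappa^>=-\ell\log((r^2+t)/Q)$. By~\eqref{eq:pot1},
\[
d_1\kappa^>\lesssim\frac1{r+|z|},\qquad d_1(\kappa-\kappa^>)\lesssim\frac{r^2}{(\rho+|z|)(r^2+t)} .
\]
By~\eqref{eq:b} and the choice of $r$, both $b_x(\kappa-\kappa^>)$ and $b_x(\kappa^>)-b_0(\kappa^>)$ are negligible. So $b_x(\kappa)$ equals $b:=b_0(\kappa^>)$ up to a negligible term. The operator $b$ is $\cO(\la z\ra^{-2})$, hence it has negligible commutators with the Toeplitz operators of all rotated logarithmic symbols. It is diagonal, and $\|b-T_{v_{r^2}}\|_1\lesssim1$ by~\eqref{eq:shift}.

On the left side of the lemma, exchange the two weights and move $e^{p\sN'(\kappa)/2}$ through $\Gamma(M_x^{-1})$. Then use~\eqref{eq:div}, centered at $x$ and with exponent $0$. This gives the bound
\[
\Lambda\big\|W_x^{1/2}\,\Gamma\big(e^{p(T_\kappa+b_x(\kappa))/2}\big)\Psi\big\|^2\asymp\Lambda\big\|e^{p\,\dG(b-T_{v_S})/2}\,W_x^{1/2}e^{K_0}\Psi\big\|^2,
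\]
where we reordered once more. In the leftmost factor, which is diagonal, $b$ can be replaced by $T_{v_{r^2}}$.
\end{proof}

The extra factor obtained here depends on $x$ through $r$. We dominate it by a mixture, independent of $r$, of the weights introduced in~\eqref{eq:tilts}. By $O_{L^1}(a)$ we mean a function of $L^1$ norm $\lesssim a$.

\begin{lemma}[\textbf{A common majorant}]\label{lem:major}\mbox{}\\
There is a measure $\mu$ on $\{0\}\cup[S,Q/2]$, of bounded mass and independent of $r$, such that on $\bigwedge^{N-1}\fh$
\[
e^{-p\sN(v_S-v_{r^2})}\lesssim\Big(\frac S{r^2}\Big)^{p\ell}\int e^{-p\theta_s\sN(y_s)}\,d\mu(s).
\]
\end{lemma}

\begin{proof}
Newton's theorem on the sphere reads
\[
(\log t)^{(s)}-\log t=\log_+(s/t)+\log(1-\min(s,t)/Q).
\]
Since $\tk+\ell\log(t/Q)=v_S-\beta-\ell\log(1+\ell/(2t))$, it implies
\begin{equation}\label{eq:ys}
y_s=\ell\log_+(s/t)-\ell s/Q+O_{L^1}(S+\log s+s^2/Q).
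\end{equation}
Let $\mu_r=1_{[S,r^2]}\,s^{-2}ds+r^{-2}\delta_{r^2}$, a measure of mass $1/S$. Then $\int\log_+(s/t)\,d\mu_r=1/t-1/r^2$ for $S\le t\le r^2$. Hence
\[
v_S-v_{r^2}=\ell\int y_s\,d\mu_r(s)+\frac{\ell^2}Q\log\frac{r^2}S+O_{L^1}(1),
\]
the constant being determined by $\int_\Sp y_s=0$. In view of~\eqref{eq:k}, this constant produces the factor $(S/r^2)^{p\ell}$.

The operators $Y_s=\max(0,-p\sN(y_s))$ commute, and
\[
\exp\Big(\ell\int Y_s\,d\mu_r\Big)\le\exp\Big(2\ell\int_S^{Q/2}Y_s\frac{ds}{s^2}\Big)+\exp\Big(\frac{2\ell\,Y_{r^2}}{r^2}\Big).
\]
We have $2\ell s^{-2}ds=\theta_s\,d\mu_*$, where $d\mu_*=\frac12S^{1/2}s^{-3/2}ds$ has mass at most $1$. By Jensen's inequality the first term is at most $1+\int e^{\theta_sY_s}d\mu_*$. For the second we use $e^a\le e+e^{1-n}e^{na}$ with $n=2r/\rho$, which bounds it by $e+e^{1-2r/\rho}\exp(\theta_{r^2}Y_{r^2})$. Finally $e^{\theta_sY_s}\le1+e^{-p\theta_s\sN(y_s)}$. So we can take $\mu=\delta_0+\mu_*+\sum_re^{-2r/\rho}\delta_{r^2}$, summing over all admissible $r$.
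\end{proof}

\section{Weighted ground states}\label{sec:proof}

Let $\bE$ be the lowest eigenvalue of $\bH$ on $\bigwedge^N\fh$, and $\gamma$ the normalized projector on its eigenspace. It is rotation invariant. We put
\[
Z_s=\Tr\big(\gamma e^{2K_s}\big),\qquad\la\,\cdot\,\ra_s=Z_s^{-1}\Tr\big(e^{K_s}\gamma e^{K_s}\,\cdot\,\big),\qquad Z_*=\Tr\big(\gamma\,We^{2K_0}\big).
\]
The eigenvalue equation gives $\la e^{K_s}\bH e^{-K_s}\ra_s=\bE$. By Proposition~\ref{pro:aux},
\begin{equation}\label{eq:small}
\la\bH\ra_s\lesssim\bE+\eta .
\end{equation}
We now estimate both sides of~\eqref{eq:HLS}, in units of $\Lambda_*=e^S(S/Q)^{p\ell}$.

\begin{lemma}[\textbf{Upper bound on the right side}]\label{lem:upper}\mbox{}\\
We have $\int I(|x|)\,dx\lesssim\Lambda_*\,(\bE+\eta)\sup_sZ_s$.
\end{lemma}

\begin{proof}
Lemmas~\ref{lem:pullback} and~\ref{lem:major}, followed by a reordering, give
\[
I(|x|)\lesssim\Lambda\Big(\frac S{r^2}\Big)^{p\ell}\int\big\|W_x^{1/2}e^{K_s}\fd_x\gamma^{1/2}\big\|_2^2\,d\mu(s).
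\]
By~\eqref{eq:pull}, the creation operator in $\fd_x$ costs a factor $S^\ell e^{p\kappa_s(x)}$. We expand the remaining pair annihilator in the $B_y$, as for~\eqref{eq:pairh}, and commute it with $e^{K_s}$. With $\xi=p\kappa_s/2$, the squared norm is then
\[
\lesssim S^{-\ell}e^{-p\kappa_s(x)}\int e^{-|y-x|}e^{2\tb_x(y)}\big\|W_x^{1/2}B_y^\xi e^{K_s}\gamma^{1/2}\big\|_2^2\,dy .
\]
We have $|y_s|\lesssim1+\log(s/S)$, so $e^{-p\kappa_s(x)}\asymp(r^2/Q)^{p\ell}$ by~\eqref{eq:pot2}. The prefactors therefore combine to $\Lambda_*$, and $r$ drops out. Integrate over $x$. By Lemma~\ref{lem:pair} and~\eqref{eq:vac}, the double integral is $\lesssim Z_s(\la\bH\ra_s+\eta)$, and~\eqref{eq:small} concludes the proof.
\end{proof}

\begin{lemma}[\textbf{Lower bound on the left side}]\label{lem:lower}\mbox{}\\
We have
\[
\Lambda_*Z_*\lesssim\big\|e^{(p-1)\sN'(\kappa)/2}R\,\gamma^{1/2}\big\|_2^2+\Lambda_*(\bE+\eta)Z_0 .
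\]
\end{lemma}

\begin{proof}
Let $G=We^{2K_0}$. Apply Lemma~\ref{lem:bochner}, case (I), with $\omega=1$ and $f=\tb+p\tk$. Since $\gamma$ is invariant, $\Tr(\gamma G\mathsf q)\le0$. By~\eqref{eq:split},
\[
\mathsf q\ge\frac{p\ell N}Q-(p-1)\frac{\sN(\beta)}S-C\sum_m\frac{n_m}{(m+1)^2}\ge\frac12-C\sum_m\frac{n_m}{(m+1)^2},
\]
because $\sN(\beta)\le2\ell S$ and $p-1\le1/(4\ell)$. Hence $Z_*\lesssim\sum_{m\le m_1}\Tr(\gamma n_mG)$ for a constant $m_1$. By~\eqref{eq:presence} with small $\eps$ and invariance again, $Z_*\lesssim\Tr(\gamma n_0G)$.

Using~\eqref{eq:pot2}, we have
\[
\Lambda_*n_0G\asymp\Lambda\,c_0^*Gc_0\lesssim\Lambda\,c_0^*\Gamma(\Pi)Gc_0+\Lambda_*\sum_{0<m<\ell}n_0n_mG .
\]
By~\eqref{eq:div}, the expectation in $\gamma$ of the first term is comparable to the norm in the statement. By~\eqref{eq:pairh}, that of the sum is $\lesssim\Lambda_*Z_0\la h\ra_0$. Finally $h\lesssim\int_{|x|\le1}h_x\,dx\le\bH$ by the first part of~\eqref{eq:presence}, so~\eqref{eq:small} applies.
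\end{proof}

It remains to show that the short-range weight cannot be very small in the weighted states.

\begin{lemma}[\textbf{Comparison of the normalizations}]\label{lem:Z}\mbox{}\\
There is a constant $C_1$, depending on $\ell$ but not on $p$, such that for all $s$
\[
Z_s\lesssim\rho^{C_1(p-1)}Z_* .
\]
\end{lemma}

\begin{proof}
In this proof $C_\ell$ and the constants in $O_{L^1}$ are independent of $p$. Let $g$ be either $p\kappa_s$ or $\tb+p\tk$. Every $g_x$ is compatible with $\kappa_s$, by Lemma~\ref{lem:log} and bilinearity, and $\Tr(\gamma e^{\sN(g_x)})$ does not depend on $x$. So~\eqref{eq:sandwich} and Jensen's inequality give
\begin{equation}\label{eq:jensen}
\big\la\sN(\bar g-p\kappa_s)\big\ra_s\le\log\frac{\Tr(\gamma e^{\sN(g)})}{Z_s}+C
\end{equation}
for $\bar g=g_x$, and hence for any average $\bar g$ of the $g_x$. We use this three times.

First take $g=p\kappa_s$, for which the logarithm vanishes, and $\bar g=g^{(s)}$. By~\eqref{eq:ys}, $\|y_s\|_{L^1}\lesssim s$, so $\kappa_s-\kappa_s^{(s)}=y_s+O_{L^1}(\theta_ss)$. Since $\theta_s^2s\lesssim1$,
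\begin{equation}\label{eq:Z1}
\theta_s\la\sN(y_s)\ra_s\ge-C .
\end{equation}

Next take the same $g$ and $\bar g=J_{S'}g$ with $S'=(p-1)S$. We have $1-J_{S'}=-S'J_{S'}\Delta$ and $\Delta\kappa_s=\ell/Q-\beta/S+O_{L^1}(1/S)$. Also $J_{S'}\beta=\beta+O_{L^1}(S')$. Therefore
\[
\kappa_s-J_{S'}\kappa_s=(p-1)\big(\beta-\ell S/Q+O_{L^1}(S'+1)\big),
\]
and
\begin{equation}\label{eq:Z2}
\la\sN(\beta)\ra_s\ge S-C_\ell(p-1)S-C .
\end{equation}

Finally take $g=\tb+p\tk$ and $\bar g=J_{S/p}\,g$. Equation~\eqref{eq:split} gives the exact identity
\[
J_{S/p}(\beta+p\kappa)=p\kappa+\ell S/Q .
\]
Moreover $J_{S/p}v_S=v_S+O_{L^1}(1)$. By the resolvent identity, $J_{S/p}-J_S$ has norm at most $2(p-1)$ on $L^1$. The kernels of $J_S$ centered at $z$ and at $0$ differ by $O_{L^1}(\min(1,|z|/\rho))$. Comparing the masses of $v_1-v_S$ and $\nu$, we thus find
\[
J_{S/p}(v_1-v_S)=\frac{\ell\log S}S\,\beta+O_{L^1}\big((p-1)\log S+1\big).
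\]
Altogether,
\[
\bar g-p\kappa_s=\frac{\ell S}Q+\frac{\ell\log S}S\,\beta+p\theta_sy_s+O_{L^1}\big((p-1)\log S+1\big).
\]
By~\eqref{eq:Z1} and~\eqref{eq:Z2}, the left side of~\eqref{eq:jensen} is at least $\log\Lambda-C_\ell(p-1)\log S-C$. Since $\Tr(\gamma e^{\sN(g)})\asymp\Lambda Z_*$, this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The energy $E(N,Q)$ is non-decreasing in $N$, as one sees by dropping the interactions of one particle. We may therefore assume~\eqref{eq:k}. Fix $p$ as in Section~\ref{sec:aux}, so close to $1$ that $C_1(p-1)\le1$. Proposition~\ref{pro:HLS} and Lemmas~\ref{lem:upper}, \ref{lem:lower} and~\ref{lem:Z} give
\[
Z_*\lesssim(\bE+\eta)\sup_sZ_s\lesssim\rho\,(\bE+\eta)\,Z_* .
\]
Since $Z_*>0$, this means that
\[
\bE+\rho^{-2}\log^2\rho\ge c/\rho,
\]
with $c>0$ independent of $\rho$ and of $Q\ge Q_0(\rho)$. Now fix $\rho$ so large that $\bE\ge c/(2\rho)$. By~\eqref{eq:aux1},
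\[
E(N,Q)\ge\frac{\bE}{C(\rho)}\ge\frac c{2\rho\,C(\rho)}\qquad\mbox{for }Q\ge Q_0(\rho).
\]
Only finitely many pairs $(N,Q)$ remain. For each of them $E(N,Q)>0$, because $H$ has no kernel when $Q<\ell(N-1)$.
\end{proof}

\section{Conclusions}

We have shown that a quasi-electron in the Laughlin liquid costs an energy that stays positive in the thermodynamic limit, at every filling $1/\ell$ with $\ell$ odd. The mechanism is the attachment of flux to the particles. It turns an excess of charge into a negative degree for Read's order parameter, and this can only be accommodated by pairs of low relative angular momentum. The argument does not depend on whether the associated plasma is a fluid or a crystal. In this respect the charge gap is as universal as the density bounds of~\cite{LRY}, and more robust than the neutral gap is believed to be.

Two questions remain \emph{open} here. One is the bound $E(N,Q)\ge c\,(\ell(N-1)-Q)$ for all $\ell$. Our use of the eigenvalue equation controls the total energy of a weighted state, whereas this bound would require control of its energy near the center of the weight. The other is the bosonic case, where a substitute for~\eqref{eq:pauli} is needed.

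\end{document}
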